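\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{problem}[equation]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\KZ}{\mathcal{KZ}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}
\title[Finite-dimensionality for rigid local systems]{Finite-dimensionality of the motives of rigid local systems and of KZ motives of chain type}
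\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Katz showed that every irreducible rigid local system on a punctured line, with quasi-unipotent local monodromy, is the top weight part of the cohomology of an explicit motive. We prove that all of these motives are finite-dimensional in the sense of Kimura and O'Sullivan, as objects of Voevodsky's category. There is no restriction on the rank, the number of singular points or the Jordan types.

More generally, we consider cyclic covers of hyperplane arrangements in which the variables are coupled in a chain. Their motives are always Schur-finite, and in the non-resonant case they are finite-dimensional Chow motives. This lifts a class of KZ motives, with any number of marked points, to finite-dimensional Chow motives which need not be of abelian type.

The proof realises an exterior power of the motive as a summand of a twisted motive of a non-commutative Hilbert scheme, and shows that the latter is zero.
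\end{abstract}

\maketitle

\section{Introduction}

Let $\mathfrak g$ be a split simple Lie algebra, let $\lambda_1,\dots,\lambda_n,\nu$ be dominant integral weights, and let $\kappa\in\Q^\times$. Our conventions on motives are collected in Section \ref{s:notation}.

\subsection{KZ motives and finite-dimensionality}

Building on work of Schechtman--Varchenko \cite{SV} and Looijenga, Belkale, Fakhruddin and Mukhopadhyay \cite{BFM} attach a Nori motive $\KZ_\kappa(\vec\lambda,\nu^*)_{\vec z}$ to these data and $n$ distinct points $\vec z$ of the line. It is cut out of the cohomology of a cyclic cover of the complement of a hyperplane arrangement. They prove a factorisation theorem for these motives and use it to study Hodge numbers. The weights are studied in \cite{BF}. Katz's rigid local systems \cite{Katz} come from covers of the same kind, and the unitary ones also arise from conformal blocks \cite{Belkale}.

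All of this concerns cohomology. A basic tool for passing from cohomology to algebraic cycles is finite-dimensionality. An object $M$ of a $\Q$-linear tensor category is \emph{even} if $\wedge^dM=0$ for some $d$, and \emph{odd} if $\Sym^dM=0$ for some $d$. It is \emph{finite-dimensional} if it is the sum of an even and an odd object. It is \emph{Schur-finite} if some Schur functor kills it, which is a weaker condition. Numerically trivial endomorphisms of a finite-dimensional motive are nilpotent. In particular, a summand with zero cohomology is zero.

Kimura and O'Sullivan conjectured that all Chow motives are finite-dimensional \cite{Kimura,Andre}. The same is expected of Voevodsky motives whose cohomology lies in one degree, cf.\ \cite[\S10]{BoSurvey}. The conjecture holds for motives \emph{of abelian type}, i.e., those generated by curves. Open curves were treated by Guletskii and Mazza \cite{Guletskii,Mazza}. The finite-dimensional Chow motives that we know from the literature are all of abelian type; see \cite[Examples 8]{DPP}, and \cite{FF} for recent cases. KZ motives and the motives of rigid local systems need not be of abelian type, so a different method is required.

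\subsection{Chains and the main theorem}

Fix $N\ge2$ and a perfect field $\kk$ containing a primitive $N$-th root of unity. For a unit $f$ on a variety $U$, let $h_c(U,f)$ be the motive with compact support of the cover $u^N=f$, projected onto a fixed faithful character of $\mu_N$.

\begin{definition}\label{d:chain}
A \emph{chain} of length $m$ is a pair $(U,f)$ of the form
\begin{gather*}
U=\{x\in\A^m : x_j\notin S_j \text{ for } j\le m,\ \ x_{j+1}\ne x_j \text{ for } j<m\},\\
f=c\prod_{j=1}^m\prod_{z\in S_j}(x_j-z)^{a_j(z)}\prod_{j=1}^{m-1}(x_{j+1}-x_j)^{b_j}.
\end{gather*}
Here the $S_j\subset\kk$ are finite sets, $c\in\kk^\times$, and the exponents are integers. The chain is \emph{of Katz type} if no $b_j$ is divisible by $N$ and there is a point $y\in S_m\setminus(S_1\cup\dots\cup S_{m-1})$ with $N\nmid a_m(y)$.
\end{definition}

The \emph{rank} of the chain is $R=(-1)^m\chi(U)$. Put $S_I=\bigcup_{j\in I}S_j$. Inclusion--exclusion over the equations $x_{j+1}=x_j$ gives
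\begin{equation}\label{e:rank}
R=\sum_{\mathcal P}\prod_{I\in\mathcal P}(|S_I|-1),
\end{equation}
where $\mathcal P$ runs over the partitions of $\{1,\dots,m\}$ into intervals. Our main result is:

\begin{theorem}\label{t:main}
If $(U,f)$ is a chain of Katz type, of length $m$ and rank $R$, then
\[
\wedge^{R+1}\bigl(h_c(U,f)[m]\bigr)=0 .
\]
Thus $h_c(U,f)$ is even if $m$ is even, and odd if $m$ is odd.
\end{theorem}

These motives are mixed in general. They are pure under the following condition. Set $a_j(z)=0$ for $z\notin S_j$, and $b_0=b_m=0$.

\begin{definition}\label{d:nr}
A chain is \emph{non-resonant} if none of the following integers is divisible by $N$:
\begin{enumerate}
\item $b_j$, for $1\le j<m$;
\item $\sum_{l=i}^ja_l(z)+\sum_{l=i}^{j-1}b_l$, for $i\le j$ and $z\in S_i\cap S_j$;
\item $\sum_{l=i}^j\sum_za_l(z)+\sum_{l=i-1}^{j}b_l$, for $i\le j$.
\end{enumerate}
\end{definition}

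In Section \ref{s:comp} we use a compactification to attach a Chow motive $M(U,f)$ to any chain. Its cohomology contains the weight $m$ part of $H^m(h_c(U,f))$.

\begin{theorem}\label{t:chow}
Let $(U,f)$ be any chain, of length $m$ and rank $R$.
\begin{enumerate}
\item The motives $h_c(U,f)$ and $M(U,f)$ are Schur-finite.
\item If the chain is non-resonant, then $h_c(U,f)=M(U,f)$ is a finite-dimensional Chow motive, with $\wedge^{R+1}(M(U,f)[m])=0$.
\end{enumerate}
\end{theorem}

\subsection{Rigid local systems}

Let $T\subset\C$ be finite. Let $\mathbb F$ be an irreducible rigid local system on $\A^1_\C\setminus T$ with quasi-unipotent local monodromy. Katz's construction, recalled in Section \ref{s:katz}, gives a motive $\mathcal K$ over $\A^1_\C\setminus T$. Its realisation is a local system in a single degree, with top weight quotient $\mathbb F$.

\begin{theorem}\label{t:rigid}
For every such $\mathbb F$, the motive $\mathcal K$ is finite-dimensional. Each fibre of $\mathbb F$, with its Hodge structure, is a direct summand of the cohomology of a Schur-finite Chow motive.
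\end{theorem}

This includes, for example, the rigid local systems of Dettweiler and Reiter with monodromy group $G_2$ \cite{DR}.

\subsection{KZ motives of chain type}

Put $\beta=\sum_i\lambda_i-\nu$. We consider two cases, in both of which $n$ is arbitrary.
\begin{enumerate}
\item[(A)] $\beta$ is a sum of distinct simple roots, and their Dynkin diagram has no branch vertex. The second condition is automatic in types $A$, $B$, $C$, $F$ and $G$.
\item[(B)] $\beta=2\alpha$ for a simple root $\alpha$, and $\lambda_i(\alpha^\vee)\ge2$ for all $i$. This is the Lawrence--Krammer case.
\end{enumerate}
In these cases the master function defines a product of chains. We call $\kappa$ non-resonant if these chains are non-resonant.

\begin{theorem}\label{t:kz}
Assume \textup{(A)} or \textup{(B)}.
\begin{enumerate}
\item For every $\kappa\in\Q^\times$, the motive $\KZ_\kappa(\vec\lambda,\nu^*)_{\vec z}$ is a subquotient of the cohomology of a Schur-finite motive.
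\item If $\kappa$ is non-resonant, it is the Nori realisation of a finite-dimensional Chow motive. For fixed weights, this holds for all $\kappa$ whose numerator is large enough in absolute value.
\end{enumerate}
\end{theorem}

We do not treat general KZ motives. For a resonant chain we prove only Schur-finiteness of the Chow motive $M(U,f)$. See Section \ref{s:problems}.

\subsection{Methods of proof}

When $m=1$, the $d$-th symmetric power of $\A^1$ is the space of monic polynomials of degree $d$. Translations in this space show that the twisted motive vanishes for large $d$. This is the classical geometric argument, due to Deligne, that explains why Dirichlet $L$-functions over function fields are polynomials. When $m>1$ the symmetric powers of $\A^m$ have no such linear structure.

We restore the linear structure by replacing $x_1,\dots,x_m$ with $d\times d$ matrices that need not commute, and each linear factor of $f$ with a determinant. This gives a unit $F$ on an open subset $Y_d$ of the non-commutative Hilbert scheme of Nori \cite{Nori,Reineke}. There are then two steps.

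First we show, for any arrangement, that $\wedge^d(h_c(U,f)[m])$ is a direct summand of $h_c(Y_d,F)$, up to twist and shift. The splitting is given by the variety of simultaneously triangular matrices. This step is suggested by the decomposition theorem for framed quiver moduli in Donaldson--Thomas theory \cite{MR,DM}, and the correspondence is the one used in cohomological Hall algebras, see \cite{Franzen}. We work directly with cycles, in the manner of de Cataldo and Migliorini \cite{dCM}.

Next we show that $h_c(Y_d,F)=0$ for large $d$ if the chain is of Katz type. To each point of $Y_d$ we attach a subspace $P$ that contains the cyclic vector and has dimension bounded independently of $d$. If $P$ is not stable under all the matrices, there are translations of the matrices that change exactly one of the determinants, and averaging over them gives zero. If $P$ is stable then it is the whole space, so $d$ is bounded. The model for $(Y_d,F)$ is the chain of matrices of random matrix theory \cite{EM}.

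\subsection{Organisation of the paper}

Section \ref{s:prelim} contains background and some elementary lemmas. The two steps above are carried out in Sections \ref{s:hilb} and \ref{s:van}, which prove Theorem \ref{t:main}. Theorem \ref{t:chow} is proved in Section \ref{s:chow}, and Theorems \ref{t:rigid} and \ref{t:kz} in Section \ref{s:app}. Section \ref{s:problems} gives examples and open problems.

\subsection{Notation}\label{s:notation}

Varieties are reduced and quasi-projective over $\kk$. Let $K=\Q(\mu_N)$. We write $\DM(S)$ for the category of constructible motives over $S$ with coefficients in $K$ \cite{CD}, and $\one$ for its unit. For $S=\operatorname{Spec}\kk$ this is Voevodsky's category of geometric motives. If $p$ is the structure map of $S$ and $\mathcal F\in\DM(S)$, we put $h_c(S,\mathcal F)=p_!\mathcal F$ and $h(S,\mathcal F)=p_*\mathcal F$.

Fix a faithful character $\tau:\mu_N(\kk)\to K^\times$. If $\kk\subset\C$ we take the inverse of the tautological character, as in \cite{BFM}. A $\mu_N$-torsor $\pi:\widehat S\to S$ determines a \emph{Kummer motive}, the $\tau$-isotypical summand of $\pi_*\one$. For the torsor $u^N=f$ we denote it by $\LL(f)$, and we write $h_c(S,f)=h_c(S,\LL(f))$ and $h(S,f)=h(S,\LL(f))$. The motive $\LL(f)$ is multiplicative in $f$ and depends only on $f$ modulo $N$-th powers.

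\section{Preliminaries}\label{s:prelim}

\subsection{Review of motives}\label{s:facts}

We use the six operations and the following facts.
\begin{enumerate}
\item[(M1)] An object of $\DM(S)$ is zero if its pullback to every geometric point is zero \cite{CD}. In particular, vanishing may be checked after extending $\kk$.
\item[(M2)] Let $P$ and $Q$ be smooth varieties, projective over a variety $B$. A cycle on $P\times_BQ$ defines a morphism in $\DM(B)$ between the direct images of $\one_P$ and $\one_Q$, with a twist $(e)[2e]$ determined by its dimension. Composition of morphisms corresponds to convolution of cycles, defined by refined intersection products. This is Jin's theorem \cite{Jin} on the relative Chow motives of Corti and Hanamura.
\item[(M3)] The category $\DM(\kk)$ has a weight structure whose heart is the category of Chow motives. If $\LL$ is a Kummer motive on a smooth variety $S$, then $h_c(S,\LL)$ has weights $\le0$ and $h(S,\LL)$ has weights $\ge0$ \cite{Bondarko,Hebert}. The weight complex functor $\DM(\kk)\to K^b(\mathrm{Chow})$ is exact and symmetric monoidal, and is the identity on Chow motives \cite{Aoki}.
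\item[(M4)] Schur-finite objects of $\DM(\kk)$ are stable under tensor products, duals, summands, shifts, twists and cones \cite{Mazza,Guletskii}.
\end{enumerate}

\subsection{Kummer motives}

\begin{lemma}\label{l:gm}
If $N\nmid b$ and $r\ge1$, then $h_c(\G_m,t^b)=0$ and $h_c(\GL_r,\det^b)=0$.
\end{lemma}

\begin{proof}
The first motive is the $\tau^b$-isotypical part of $h_c(\G_m,\one)$ for the multiplication action of $\mu_N$. The triangle $h_c(\G_m,\one)\to h_c(\A^1,\one)\to\one$ is equivariant, and $\mu_N$ acts trivially on the last two terms. This gives the first claim. The second follows from the K\"unneth formula, since $\det:\GL_r\to\G_m$ is a trivial fibration.
\end{proof}

Let $X$ be smooth and projective, let $U\subset X$ be the complement of a simple normal crossings divisor, and let $f$ be a unit on $U$. Let $X^0$ be the complement in $X$ of those components along which the order of $f$ is not divisible by $N$. The torsor $u^N=f$ extends to $X^0$. Let $\overline\LL$ be its Kummer motive.

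\begin{lemma}\label{l:clean}
The map $h_c(X^0,\overline\LL)\to h(X^0,\overline\LL)$ is an isomorphism, and this object is a Chow motive.
\end{lemma}

\begin{proof}
By (M3) it suffices to show that $j_*\overline\LL$ vanishes on $X\setminus X^0$, where $j:X^0\to X$ is the inclusion. \'Etale locally, $X\setminus X^0$ is given by $t_1\cdots t_r=0$, and $\overline\LL=\LL(\prod t_i^{e_i})$ with $N\nmid e_i$. Let $X'\to X$ be the cover obtained by extracting $N$-th roots of the $t_i$, and let $j'$ be the base change of $j$. Then $j_*\overline\LL$ is the summand of the direct image of $j'_*\one$ for a character of $\mu_N^r$ that is nontrivial on each factor.

Consider the stratum of $X'$ on which exactly the $t_i$ with $i\in I$ vanish. By purity, the restriction of $j'_*\one$ to it is a successive extension of shifted Tate twists of $\one$. The factors of $\mu_N^r$ indexed by $I$ act trivially on these. So our summand vanishes there if $I\ne\emptyset$.
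\end{proof}

\subsection{Two lemmas on tensor categories}

\begin{lemma}\label{l:sharp}
Let $C\in\DM(\kk)$ and let $R$ be the trace of its identity. If $\wedge^dC=0$ for some $d$, then $R$ is a non-negative integer and $\wedge^{R+1}C=0$.
\end{lemma}

\begin{proof}
Take $d$ minimal, and let $\mathsf a_d$ be the antisymmetriser on $C^{\otimes d}$. Its partial trace over the last factor is $d^{-1}(R-d+1)\,\mathsf a_{d-1}$. Since $\mathsf a_d=0$ and $\mathsf a_{d-1}\ne0$, we get $d=R+1$.
\end{proof}

\begin{lemma}\label{l:sandwich}
Let $B'\xrightarrow{\gamma}M\xrightarrow{\delta}B$ be morphisms of Chow motives with $\delta\gamma=0$. Suppose that $\wedge^e$ kills both $\mathrm{Cone}(\gamma)$ and $\mathrm{Cone}(\delta)[-1]$. Then $\wedge^{2e-1}M=0$. The same holds with $\Sym$ in place of $\wedge$.
\end{lemma}

\begin{proof}
We treat $\wedge$; the other case is identical. By (M3), the complex $\wedge^s[M\to B]$, with $M$ in degree $0$, is contractible for $s\ge e$. Its first differential
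\[
1\otimes\delta:\wedge^sM\longrightarrow\wedge^{s-1}M\otimes B
\]
is therefore split injective. Apply this for $s=2e-1,\dots,e$. If $\mathsf a$ is the antisymmetriser on $M^{\otimes(2e-1)}$, we obtain a morphism $r$ with
\[
\mathsf a=r\circ(1^{\otimes(e-1)}\otimes\delta^{\otimes e})\circ\mathsf a .
\]
In the same way, the last differential of $\wedge^s[B'\to M]$ is split surjective, so
\[
\mathsf a=\mathsf a\circ(1^{\otimes(e-1)}\otimes\gamma^{\otimes e})\circ r'
\]
for some $r'$. Hence $\mathsf a=\mathsf a^2=r\,(1\otimes\delta^{\otimes e})\,\mathsf a\,(1\otimes\gamma^{\otimes e})\,r'$. Any two $e$-element subsets of a set with $2e-1$ elements meet. So each permutation in the middle factor $\mathsf a$ contributes a tensor factor $\delta\gamma=0$.
\end{proof}

\section{Exterior powers and non-commutative Hilbert schemes}\label{s:hilb}

In this section the arrangement is arbitrary. Let $\mathcal A$ be a finite set of polynomials of degree one on $\A^m$, let $U$ be the locus where none of them vanishes, and let $f=c\prod_{\ell\in\mathcal A}\ell^{e_\ell}$.

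\subsection{The matrix version of an arrangement}

Let $V=\kk^d$. The non-commutative Hilbert scheme is
\[
H_d=\{(X_1,\dots,X_m,v)\in\End(V)^m\times V : \kk\langle X_1,\dots,X_m\rangle v=V\}/\GL(V).
\]
The action is free, and $H_d$ is smooth of dimension $(m-1)d^2+d$. It carries a universal bundle $\mathcal V$ of rank $d$. It is projective over the affine quotient $\End(V)^m/\!\!/\GL(V)$, whose geometric points are the semisimple $d$-dimensional modules over the free algebra. See \cite{Reineke} for these facts.

For $\ell\in\mathcal A$, the function $\det\ell(X)$ is invariant. Let $B$ be the open subset of the affine quotient where none of these functions vanishes, and let $Y=Y_d\subset H_d$ be its inverse image. We have the unit
\[
F=c^d\prod_{\ell\in\mathcal A}\bigl(\det\ell(X)\bigr)^{e_\ell}
\]
on $B$, and hence on $Y$.

\begin{proposition}\label{p:summand}
Up to a twist and a shift, $\wedge^d(h_c(U,f)[m])$ is a direct summand of $h_c(Y_d,F)$.
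\end{proposition}

\subsection{The triangular correspondence}

Diagonal matrices give a morphism $U^d\to B$. It is finite, because the diagonal entries are roots of characteristic polynomials. The underlying set of $U^d\times_BU^d$ is the union of the graphs $\Gamma_\sigma$ of the permutations $\sigma\in\mathfrak S_d$. Each graph has dimension $md$.

Let $\pi:Z\to Y$ be the variety of complete flags in $\mathcal V$ that are stable under all the $X_j$. If $\mathfrak b$ is the space of upper triangular matrices, then $Z$ is the quotient of an open subset of $\mathfrak b^m\times V$ by a free action of the Borel subgroup. So $Z$ is smooth of dimension $(m-1)d(d+1)/2+d$, and it is projective over $B$. The diagonal entries give a smooth morphism $a:Z\to U^d$ over $B$, which is therefore proper.

The correspondence $a_*\pi^*\pi_*a^*$ is the image in $U^d\times_BU^d$ of the refined intersection class on $Z\times_YZ$. This class has dimension $2\dim Z-\dim Y=md$. Hence
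\[
a_*\pi^*\pi_*a^*=\sum_{\sigma\in\mathfrak S_d}c_\sigma[\Gamma_\sigma]
\]
for some integers $c_\sigma$.

\begin{lemma}\label{l:sign}
We have $c_\sigma=\varepsilon\cdot\operatorname{sgn}(\sigma)^{m-1}$, where $\varepsilon=\pm1$ does not depend on $\sigma$.
\end{lemma}

\begin{proof}
The $c_\sigma$ are multiplicities of irreducible components. So we may restrict everything to the open subset of $B$ where $X_1$ has distinct eigenvalues. Let $Y'\to Y$ be the \'etale $\mathfrak S_d$-cover that orders these eigenvalues. On $Y'$ we have the decomposition into eigenlines $\mathcal V=L_1\oplus\dots\oplus L_d$. Put $\xi_i=c_1(L_i)$.

A stable flag is determined by an ordering of the eigenvalues, so $Z$ embeds in $Y'$. It is the transversal zero locus of the section of
\[
\mathcal E=\bigoplus_{i<i'}\Hom(L_i,L_{i'})^{\oplus(m-1)}
\]
given by the entries of $X_2,\dots,X_m$ below the diagonal. The scheme $Z\times_YZ$ is the disjoint union of the intersections $Z\cap\sigma Z$ in $Y'$, one lying over each graph.

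The translate $\sigma Z$ is the zero locus of a section of a bundle $\mathcal E_\sigma$. This bundle is obtained from $\mathcal E$ by dualising the summands indexed by the pairs whose order is reversed. Thus $c_{\rm top}(\mathcal E_\sigma)=\operatorname{sgn}(\sigma)^{m-1}c_{\rm top}(\mathcal E)$. Pushing the intersection class forward to $Z$ and then to $U^d$, we find
\[
c_\sigma=\operatorname{sgn}(\sigma)^{m-1}\varepsilon,\qquad
\varepsilon=\int_{\Phi}\ \prod_{i=1}^d\ \prod_{i'>i}(\xi_{i'}-\xi_i)^{m-1},
\]
where $\Phi$ is a geometric fibre of $a$.

A point of $\Phi$ is given by the components of $v$ and the entries of $X_2,\dots,X_m$ above the diagonal, modulo the diagonal torus. These data form maps
\[
\mathcal O\oplus\bigoplus_{i'>i}L_{i'}^{\oplus(m-1)}\longrightarrow L_i,\qquad 1\le i\le d.
\]
Every submodule is a sum of eigenlines. By descending induction on $i$, the vector $v$ is cyclic exactly when all these maps are nonzero. So $\Phi$ is a tower of projective bundles, built in the order $i=d,\dots,1$. Stage $i$ has relative dimension $(m-1)(d-i)$, and $L_i$ is its $\mathcal O(1)$.

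The $i$-th factor of the integrand is a polynomial in $\xi_i$ of degree $(m-1)(d-i)$. Its leading coefficient is $\pm1$, and its other coefficients come from earlier stages. Integrating over the stages $i=1,2,\dots,d$ in turn gives $\varepsilon=\pm1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:summand}]
Pull back all the varieties and cycles along the torsor $\widehat B\to B$ given by $u^N=F$. The resulting correspondences are $\mu_N$-equivariant. Apply (M2) over $\widehat B$, push forward to $\operatorname{Spec}\kk$ with compact support, and take $\tau$-isotypical parts. By Lemma \ref{l:sign}, the idempotent
\[
\frac1{d!}\sum_\sigma\operatorname{sgn}(\sigma)^{m-1}\sigma
\]
of $h_c(U^d,F)$ factors through a twist and shift of $h_c(Y,F)$.

The pullback of $F$ to $U^d$ is the product of the $d$ pullbacks of $f$. So the K\"unneth formula identifies $h_c(U^d,F)$ with $h_c(U,f)^{\otimes d}$, compatibly with permutations. Shifting each factor by $m$ twists the action of $\mathfrak S_d$ by $\operatorname{sgn}^m$. The image of the idempotent is therefore $\wedge^d(h_c(U,f)[m])[-md]$.
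\end{proof}

\section{The vanishing theorem}\label{s:van}

Now let $(U,f)$ be a chain of Katz type, with $y$ as in Definition \ref{d:chain}. The set $\mathcal A$ consists of the $x_j-z$ for $z\in S_j$ and the $x_{j+1}-x_j$. Put
\[
D_j=X_{j+1}-X_j,\qquad S_j'=S_j\setminus\{y\},\qquad d_0=\prod_{j=1}^m(2|S_j|+3).
\]
Note that $S_j'=S_j$ for $j<m$.

\begin{proposition}\label{p:van}
If $d>d_0$, then $h_c(Y_d,F)=0$.
\end{proposition}

\subsection{A subspace of bounded dimension}

Let $(X_1,\dots,X_m,v)$ be a tuple over an extension field of $\kk$, with $v$ not necessarily cyclic. Assume that $X_j-z$ is invertible for all $j$ and all $z\in S'_j$. Define subspaces of $V$ by $P_0=0$, $I_1=\langle v\rangle$ and
\begin{equation}\label{e:rec}
P_j=P_{j-1}+I_j+\sum_{z\in S_j'}(X_j-z)^{-1}I_j,\qquad I_{j+1}=I_j+D_jP_j .
\end{equation}
Put $P=P_m$. It contains $I_1,\dots,I_m$ and $P_1,\dots,P_m$. The definition involves neither $D_j^{-1}$ nor $(X_m-y)^{-1}$.

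\begin{lemma}\label{l:P}
\leavevmode
\begin{enumerate}
\item We have $v\in P$ and $\dim P\le d_0$. The submodule generated by $v$ contains $P$.
\item Let $E_1,\dots,E_m$ be endomorphisms of $V$ that kill $P$ and have image in $P$. Suppose that $X_j+E_j-z$ is invertible for all $z\in S'_j$. Then $(X+E,v)$ has the same subspaces $I_j$ and $P_j$ as $(X,v)$. If $v$ is cyclic for $X$, then it is cyclic for $X+E$.
\item If $X_m-y$ is invertible and $(X_m-y)^{-1}I_m\subset P$, then $X_mP\subset P$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $I_j\subset P_j$, we have $\dim I_{j+1}\le2\dim P_j$. Hence $\dim P_{j+1}\le(2|S_{j+1}|+3)\dim P_j$, which gives the bound. The last claim holds because the inverse of a matrix is a polynomial in that matrix.

(2) The operators $X_j+E_j$ and $X_j$ agree on $P$. For $w\in I_j$ and $z\in S'_j$, the vector $u=(X_j-z)^{-1}w$ lies in $P$, so $(X_j+E_j-z)u=w$. The space $D_jP_j$ is also unchanged. By induction all the subspaces are unchanged. By (1), the $(X+E)$-submodule generated by $v$ contains $P$. It is then stable under each $E_j$, and so under each $X_j$.

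(3) For $z\in\kk\setminus\{y\}$ put $P_{j,z}=\{u\in P_j:(X_j-z)u\in I_j\}$. If $u\in P_{j,z}$ and $j<m$, then
\[
(X_{j+1}-z)u=(X_j-z)u+D_ju\in I_{j+1}.
\]
Thus $P_{j,z}\subset P_{j+1,z}$. It follows from \eqref{e:rec} by induction that $P_j=I_j+\sum_{z\ne y}P_{j,z}$. For $u\in P_{m,z}$, the hypothesis gives
\[
(z-y)(X_m-y)^{-1}u=u-(X_m-y)^{-1}(X_m-z)u\in P .
\]
So $P$ is stable under $(X_m-y)^{-1}$, and hence under $X_m$.
\end{proof}

\subsection{Proof of Proposition \ref{p:van}}

\subsubsection{The strata}

Let $Y^\flat\subset H_d$ be the open subset where $X_j-z$ is invertible for all $j$ and all $z\in S'_j$. It contains $Y$. Stratify $Y^\flat$ by the dimensions of $I_1,P_1,I_2,P_2,\dots$, in this order. At each stage the next subspace is the image of a map of vector bundles. So there are finitely many strata $\Sigma$, they are locally closed, and the $I_j$ and $P_j$ are subbundles of $\mathcal V|_\Sigma$. By the localisation triangle it suffices to treat each $\Sigma\cap Y$.

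For $0\le j\le m$, let $\Sigma_j\subset\Sigma$ be the closed subset where $X_iP\subset P$ for all $i>j$. Then $\Sigma_m=\Sigma$. At a point of $\Sigma_0$, the space $P$ is a submodule containing $v$, so $P=V$. Since $d>d_0$, the set $\Sigma_0$ is empty. It therefore suffices to treat $(\Sigma_j\setminus\Sigma_{j-1})\cap Y$ for each $j\ge1$.

Fix $j$, and single out one element of $\mathcal A$:
\[
\ell_0=\begin{cases}x_m-y&\text{if } j=m,\\ x_{j+1}-x_j&\text{if } j<m.\end{cases}
\]
Its exponent $b$ in $f$ is not divisible by $N$. Let $\Theta\subset\Sigma_j\setminus\Sigma_{j-1}$ be the open subset where $\ell(X)$ is invertible for all $\ell\in\mathcal A\setminus\{\ell_0\}$. Then $\Theta\cap Y$ is the locus $\det\ell_0(X)\ne0$, and
\[
F=G\cdot\bigl(\det\ell_0(X)\bigr)^b
\]
for a unit $G$ on $\Theta$. Let $\mathcal F\in\DM(\Theta)$ be the extension by zero of $\LL(F)$. We must show that $h_c(\Theta,\mathcal F)=0$.

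\subsubsection{The translations}

Define a subbundle $W\subset P^{\oplus m}$ on $\Theta$ as follows.
\begin{itemize}
\item[--] If $j=m$, it consists of the $(w_1,\dots,w_m)$ with $w_1\in I_1$ and $w_{i+1}-w_i\in D_iP_i$ for all $i<m$. This is a subbundle because the $D_i$ are invertible on $\Theta$. By \eqref{e:rec} we have $w_i\in I_i$, and $w\mapsto w_m$ maps $W$ onto $I_m$.
\item[--] If $j<m$, it consists of the tuples with $w_1=\dots=w_j=0$ and $w_{j+1}=\dots=w_m\in P$.
\end{itemize}
Let $p:\mathcal G\to\Theta$ be the total space of the vector bundle $\Hom(\mathcal V/P,W)$. A point of $\mathcal G$ over $(X,v)$ is a tuple $E=(E_1,\dots,E_m)$ of endomorphisms that kill $P$ and have image in $P$. In both cases
\[
\ell_0(X+E)=\ell_0(X)+E_m .
\]

We claim that
\begin{equation}\label{e:det}
\det\ell(X+E)=\det\ell(X)\qquad\text{for all }\ell\in\mathcal A\setminus\{\ell_0\}.
\end{equation}
The difference $E_\ell=\ell(X+E)-\ell(X)$ kills $P$. It suffices to show that its image lies in $\ell(X)P$, for then $\ell(X)^{-1}E_\ell$ has square zero.

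Suppose $j=m$. If $\ell=x_i-z$, then $z\in S'_i$ and the image lies in $I_i\subset(X_i-z)P$. If $\ell=x_{i+1}-x_i$, the image lies in $D_iP_i$. Now suppose $j<m$. Then $E_\ell=0$ unless $\ell=x_i-z$ with $i>j$. In that case $P$ is stable under $X_i$, so $\ell(X)P=P$. This proves \eqref{e:det}.

By \eqref{e:det} and Lemma \ref{l:P}(2), the tuple $(X+E,v)$ is a point of $\Sigma$. Since $X+E$ agrees with $X$ on $P$, this point lies in $\Theta$ and has the same space $W$. As our varieties are reduced, we obtain a morphism
\[
q:\mathcal G\longrightarrow\Theta,\qquad (X,v,E)\longmapsto(X+E,v).
\]
Moreover $q=p\circ\iota$, where $\iota$ is the involution $(X,v,E)\mapsto(X+E,v,-E)$ of $\mathcal G$. If $e$ is the rank of $\mathcal G$, it follows that
\[
h_c(\mathcal G,q^*\mathcal F)\simeq h_c(\mathcal G,p^*\mathcal F)\simeq h_c(\Theta,\mathcal F)(-e)[-2e].
\]
So it suffices to show that $p_!q^*\mathcal F=0$.

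\subsubsection{The fibres}

By (M1) and base change, we may work on the fibre of $p$ over a geometric point $(X,v)$. If $\det\ell_0(X+E)=0$ for all $E$, then $q^*\mathcal F$ is zero on this fibre. Otherwise, after translating the fibre, we may assume that $A=\ell_0(X)$ is invertible. Consider the linear map
\[
\phi:W\longrightarrow V/P,\qquad w\longmapsto A^{-1}w_m \bmod P .
\]

This map is nonzero. Indeed, suppose that $\phi=0$. If $j=m$, then $P$ is stable under $X_m$ by Lemma \ref{l:P}(3). If $j<m$, then $P$ is stable under $D_j$ and $X_{j+1}$, and so under $X_j$. In both cases the point would lie in $\Sigma_{j-1}$, which it does not.

Let $Q\ne0$ be the image of $\phi$. Since $A^{-1}E_m$ kills $P$, we have
\[
\det(A+E_m)=\det A\cdot\det\nolimits_{V/P}(1+\phi E)=\det A\cdot\det\nolimits_Q(1+\phi E|_Q).
\]
The linear map $E\mapsto\phi E|_Q$ from $\Hom(V/P,W)$ to $\End(Q)$ is surjective. By \eqref{e:det}, the function $q^*G$ is constant on the fibre. Hence the locus $\det(A+E_m)\ne0$ is the product of $\GL(Q)$ and an affine space, and $q^*F$ is a constant multiple of $\det^b$ on it. Its twisted motive with compact support is zero by Lemma \ref{l:gm}. This proves Proposition \ref{p:van}. \qed

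\subsection{Proof of Theorem \ref{t:main}}

By Propositions \ref{p:summand} and \ref{p:van}, we have $\wedge^d(h_c(U,f)[m])=0$ for $d>d_0$. The trace of the identity of $h_c(U,f)[m]$ can be computed in \'etale cohomology. It equals $(-1)^m\chi(U)=R$, because the cover has degree invertible in $\kk$. Now apply Lemma \ref{l:sharp}. \qed

\section{Arbitrary chains and Chow motives}\label{s:chow}

By (M1) we may assume in the proofs of this section that $\kk$ is infinite. A chain of length zero is a point together with a constant; its motive is invertible and even.

\subsection{Adding a variable}

Let $(U,f)$ be a chain of length $m\ge1$ and let $y\in\kk\setminus\bigcup_jS_j$. Let $i:U_y\to U$ be the divisor $x_m=y$. Then $(U_y,f)$ is a chain of length $m-1$.

\begin{lemma}\label{l:add}
Suppose that no $b_j$ is divisible by $N$. There is a morphism $i_*i^*\LL(f)(-1)[-2]\to\LL(f)$ in $\DM(U)$ such that the induced map
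\[
\gamma:h_c(U_y,f)(-1)[-2]\longrightarrow h_c(U,f)
\]
has $\mathrm{Cone}(\gamma)[m]$ even.
\end{lemma}

\begin{proof}
Let $(U^+,f^+)$ be the chain of length $m+1$ with $S_{m+1}=\{y\}$ and
\[
f^+=f\cdot\frac{x_{m+1}-x_m}{x_{m+1}-y}=f\cdot\bigl(1-(x_m-y)s\bigr),\qquad s=\frac1{x_{m+1}-y}.
\]
It is of Katz type. Let $\widetilde U\subset U\times\A^1$ be the locus $1-(x_m-y)s\ne0$, and let $g:\widetilde U\to U$ be the projection. Then $\widetilde U$ is the union of the open subset $U^+=\{s\ne0\}$ and the section $\{s=0\}$.

By Lemma \ref{l:gm}, the motive $g_!\LL(f^+)$ vanishes outside $U_y$. Over $U_y$ the fibres of $g$ are affine lines and $f^+=f$. Hence $g_!\LL(f^+)=i_*i^*\LL(f)(-1)[-2]$. Restriction to $s=0$ gives the required morphism. The localisation triangle shows that $\mathrm{Cone}(\gamma)\simeq h_c(U^+,f^+)[1]$, and Theorem \ref{t:main} applies.
\end{proof}

\begin{proposition}\label{p:schur}
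For every chain, $h_c(U,f)$ is Schur-finite.
\end{proposition}

\begin{proof}
We use induction on $m$ and (M4). If no $b_j$ is divisible by $N$, the claim follows from Lemma \ref{l:add}. If $N\mid b_j$, we may assume that $b_j=0$. Putting back the hyperplane $x_{j+1}=x_j$ then gives a product of two shorter chains. The complement of $U$ in this product is a chain of length $m-1$, and we conclude by the localisation triangle.
\end{proof}

\subsection{The compactification}\label{s:comp}

Put $\overline S_j=S_j\cup\{\infty\}$. The complement of $U$ in $(\PP^1)^m$ consists of the divisors $x_j=z$ for $z\in\overline S_j$ and the divisors $x_j=x_{j+1}$. Locally they form a graphic arrangement, whose irreducible flats of codimension at least two correspond to $2$-connected subgraphs. These flats are
\begin{equation}\label{e:flats}
x_i=x_{i+1}=\dots=x_j=z,\qquad i<j,\quad z\in\overline S_i\cap\overline S_j .
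\end{equation}
Blow them up in order of increasing dimension. The result is a smooth projective variety $X$ in which $X\setminus U$ has simple normal crossings \cite{DP}. The orders of $f$ along the boundary components are the integers in (1) and (2) of Definition \ref{d:nr}, and the negatives of those in (3).

With the notation of Lemma \ref{l:clean}, we define the Chow motive
\[
M(U,f)=h_c(X^0,\overline\LL).
\]
The kernel of $H^m(h_c(U,f))\to H^m(M(U,f))$ has weights less than $m$, and the target is pure of weight $m$. So the weight $m$ part of the source embeds in the target.

\begin{lemma}\label{l:strata}
If $Z\subset X^0$ is a locally closed union of strata of $X$, then $h_c(Z,\overline\LL)$ is Schur-finite.
\end{lemma}

\begin{proof}
By \cite{DP}, each open stratum of $X$ is a product of factors of two kinds. One factor is an open stratum of the original arrangement in $(\PP^1)^m$. Each of the others comes from the central arrangement on the normal space to a flat \eqref{e:flats}, which has equations of the form $u_l=0$ and $u_l=u_{l+1}$. One imposes some of these equations, removes the remaining hyperplanes, and projectivises.

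Setting a variable equal to a constant splits a chain into two. Identifying two consecutive variables shortens a chain. Projectivising amounts to setting $u_l=1$, where $u_l=0$ is one of the removed hyperplanes. So each open stratum is a product of varieties of the form in Definition \ref{d:chain}.

Such a product has trivial Picard group, and its units are constant multiples of monomials in the defining linear forms. Thus $\overline\LL$ restricts to an external product of Kummer motives of chains. Now use Proposition \ref{p:schur} and (M4).
\end{proof}

\subsection{Proof of Theorem \ref{t:chow}}

Part (1) follows from Proposition \ref{p:schur} and Lemma \ref{l:strata}.

Suppose that the chain is non-resonant. Then $X^0=U$, so Lemma \ref{l:clean} shows that $M=h_c(U,f)=h(U,f)$ is a Chow motive. Choose distinct points $y,y'\in\kk\setminus\bigcup_jS_j$. In the chain $(U_y,f)$, the exponent $b_{m-1}$ becomes the exponent of $x_{m-1}-y$. So the integers attached to this chain by Definition \ref{d:nr} are among those attached to $(U,f)$. Hence $(U_y,f)$ and $(U_{y'},f)$ are non-resonant, and
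\[
B'=h_c(U_y,f)(-1)[-2],\qquad B=h(U_{y'},f)
\]
are Chow motives.

Lemma \ref{l:add} gives $\gamma:B'\to M$ with $\mathrm{Cone}(\gamma)[m]$ even. Now apply the same lemma to $f^{-1}$ and $y'$, and take Verdier duals. We get a map $\delta:M\to B$ with $\mathrm{Cone}(\delta)[m-1]$ even. It is induced by a morphism in $\DM(U)$ from $\LL(f)$ to an object supported on $U_{y'}$.

The composite $\delta\gamma$ is induced by a morphism between objects supported on the disjoint closed sets $U_y$ and $U_{y'}$. So $\delta\gamma=0$. Lemma \ref{l:sandwich}, with $\wedge$ for $m$ even and $\Sym$ for $m$ odd, shows that $M[m]$ is even. Lemma \ref{l:sharp} gives the exponent $R+1$. \qed

\section{Rigid local systems and KZ motives}\label{s:app}

\subsection{Proof of Theorem \ref{t:rigid}}\label{s:katz}

We use the following theorem of Katz \cite[Chapter 8, Theorem 8.4.1]{Katz}. Suppose that the eigenvalues of the local monodromies of $\mathbb F$ lie in $\mu_N$. Then there are an integer $m\ge0$, integers $a_j(z)$, and integers $b_1,\dots,b_m$ not divisible by $N$, with the following property. Put
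\begin{gather*}
\mathcal U=\{x\in\A^{m+1}:x_j\notin T,\ x_{j+1}\ne x_j\},\\
f=\prod_{j=1}^{m+1}\prod_{z\in T}(x_j-z)^{a_j(z)}\prod_{j=1}^m(x_{j+1}-x_j)^{b_j},
\end{gather*}
and let $\pi:\mathcal U\to\A^1\setminus T$ be the last coordinate. The realisation of $\mathcal K=\pi_!\LL(f)$ is a local system in degree $m$ with weights at most $m$, and its weight $m$ quotient is $\mathbb F$.

If $m=0$, then $\mathcal K$ is a Kummer motive and the theorem is clear. Let $m\ge1$, and let $y$ be any point of the scheme $\A^1\setminus T$, possibly the generic point. The fibre of $\pi$ over $y$ is a chain over the residue field, with $S_j=T$ for $j<m$ and $S_m=T\cup\{y\}$. Its exponent at $y$ is $b_m$, so it is of Katz type. Its rank $R$ does not depend on $y$. Theorem \ref{t:main} and (M1) give
\[
\wedge^{R+1}(\mathcal K[m])=0\quad\text{in }\DM(\A^1\setminus T).
\]
For $y\in\C\setminus T$, the Hodge structure $\mathbb F_y$ embeds in $H^m(M(\pi^{-1}(y),f))$ by Section \ref{s:comp}. It is a direct summand because the target is polarisable. This Chow motive is Schur-finite by Theorem \ref{t:chow}(1). \qed

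\subsection{Proof of Theorem \ref{t:kz}}

\subsubsection{The construction of KZ motives}

We recall what we need from \cite[\S3]{BFM}. Write $\beta=\alpha_1+\dots+\alpha_m$ as a sum of simple roots. For fixed $\vec z$, the master function is a constant multiple of
\[
\mathcal R=\prod_{j,i}(x_j-z_i)^{(\lambda_i,\alpha_j)/\kappa}\prod_{j<l}(x_j-x_l)^{-(\alpha_j,\alpha_l)/\kappa}.
\]
For suitable $N$, its $N$-th power is a unit $f$ on the complement of the hyperplanes $x_j=z_i$ and $x_j=x_l$.

Take a normal crossings compactification of this complement. Let $V$, respectively $V'$, be obtained by deleting the boundary components along which the residue of $d\log\mathcal R$ is not a positive, respectively non-negative, integer. The KZ motive is the image of
\begin{equation}\label{e:kz}
H^m(V',j'_!\LL(f))\longrightarrow H^m(V,j_!\LL(f)),
\end{equation}
projected onto the sign character of the group permuting variables with the same root. Here $j$ and $j'$ are the inclusions of the complement. If the hyperplanes with exponent zero are omitted from the arrangement, the original image is a subquotient of the new one \cite[\S3.1.4]{BFM}.

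Omit these hyperplanes. In case (A) what remains is a product $(U,f)$ of chains, one for each component of the Dynkin diagram of the $\alpha_j$, with
\[
S_j=\{z_i:(\lambda_i,\alpha_j)\ne0\}.
\]
The permutation group is trivial. In case (B) nothing is omitted, and $(U,f)$ is a chain of length two with an action of $\mathfrak S_2$. We use the compactification of Section \ref{s:comp}.

\subsubsection{Part (1)}

The motive $h(V,j_!\LL(f))$ is a successive extension of shifts of the $h(Z,\overline\LL)$, where $Z$ runs over $V$ and the intersections of its boundary components. Each $Z$ is smooth, so $h(Z,\overline\LL)$ is dual to $h_c(Z,\overline\LL^{-1})$ up to twist and shift. By Lemma \ref{l:strata} and (M4), the motive $h(V,j_!\LL(f))$ is Schur-finite.

\subsubsection{Part (2)}

The integers in Definition \ref{d:nr} have the form $Ne/\kappa$, where $e$ lies in a finite set of rational numbers that does not depend on $\kappa$. No $e$ is zero. In case (A), each $e$ is a sum of non-negative terms. It could vanish only if some $\alpha_j$ were orthogonal to all the $\lambda_i$ and to the other $\alpha_l$, and then $\nu$ would not be dominant. In case (B), put $n_i=\lambda_i(\alpha^\vee)$. The values of $2e/(\alpha,\alpha)$ are
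\[
-2,\qquad n_i,\qquad 2n_i-2,\qquad \textstyle\sum n_i-2,\qquad 2\sum n_i-2 .
\]
They are nonzero because $n_i\ge2$, and $\sum n_i\ge4$ by the dominance of $\nu$. So $\kappa$ is non-resonant once its numerator is large enough.

Let $\kappa$ be non-resonant. Then $V=V'=U$, and the image of \eqref{e:kz} is $H^m(U,\LL(f))$. By Theorem \ref{t:chow}(2), the motive $h(U,f)=h_c(U,f)$ is a finite-dimensional Chow motive. Its cohomology lies in degree $m$ because $U$ is affine. In case (B) we take the summand for the sign character, and we are done.

In case (A) the KZ motive is a subquotient of $H^m(U,\LL(f))$, and it remains to compare ranks. The rank of the KZ motive is the multiplicity of $V_\nu$ in $\bigotimes_iV_{\lambda_i}$. This is the coefficient of $e^{-\beta}$ in
\begin{equation}\label{e:mult}
\prod_{\alpha>0}(1-e^{-\alpha})\prod_ie^{-\lambda_i}\operatorname{ch}V_{\lambda_i}.
\end{equation}
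We may compute modulo the $e^{-2\alpha_j}$, and modulo $e^{-\alpha}$ for all other simple roots $\alpha$. The positive roots that survive are the sums $\alpha_I=\sum_{j\in I}\alpha_j$ over connected subdiagrams $I$.

In the Weyl numerator for $\lambda_i$, only the stabiliser of $\lambda_i$ survives. Indeed, any other $w$ involves a simple reflection $s_\alpha$ with $(\lambda_i,\alpha)\ne0$, and then $\alpha$ has coefficient at least $2$ in $\lambda_i+\rho-w(\lambda_i+\rho)$. Hence
\[
e^{-\lambda_i}\operatorname{ch}V_{\lambda_i}\equiv\prod_{I:\,(\lambda_i,\alpha_I)\ne0}(1+e^{-\alpha_I}).
\]
So \eqref{e:mult} is congruent to $\prod_I\bigl(1+(|S_I|-1)e^{-\alpha_I}\bigr)$. By \eqref{e:rank}, the coefficient of $e^{-\beta}$ is $(-1)^m\chi(U)$, which is the rank of $H^m(U,\LL(f))$. \qed

\section{Examples and problems}\label{s:problems}

\subsection{Examples}

\begin{example}\label{ex:nonab}
Let $\mathfrak g=\mathfrak{sl}_4$ and $\kappa=2$. For an odd integer $l\ge1$ take
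\[
\vec\lambda=(\rho,\varpi_3,\underbrace{\varpi_1,\dots,\varpi_1}_{l}),\qquad\nu=\rho+(l-1)\varpi_1 .
\]
Then $\beta=\alpha_1+\alpha_2+\alpha_3$ and all nonzero exponents in $\mathcal R$ equal $1/2$. Each sum in Definition \ref{d:nr} has an odd number of nonzero terms, so $\kappa$ is non-resonant. By \eqref{e:rank} the rank is $3l+1$. Thus the KZ motive is the realisation of an odd Chow motive for every $\vec z$.

We claim that it is not of abelian type for very general $\vec z$. If it were, the Lie algebra of its Mumford--Tate group would have only the Hodge types $(-1,1)$, $(0,0)$ and $(1,-1)$. The Lie algebra $\mathfrak h$ of the algebraic monodromy group is a sub-Hodge structure of it \cite{AndreMT}. Let $\mathsf N$ be the logarithm of the unipotent part of the monodromy around $z_1=z_2$. The monodromy theorem \cite{Schmid} would then give $(\operatorname{ad}\mathsf N)^3=0$ on $\mathfrak h$.

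First let $l=1$, and put $(z_1,z_2,z_3)=(0,y,1)$. Use the coordinates
\[
u_1=x_1,\qquad u_2=x_2/x_1,\qquad u_3=x_3/x_2,\qquad u_4=y/x_3.
\]
Up to a twist of finite order, our local system in $y$ is the multiplicative convolution of four copies of $\sqrt{1-u}$. This is the hypergeometric system with parameters $(\frac12,\frac12,\frac12,\frac12;1,1,1,1)$. Its monodromy Lie algebra is $\mathfrak{sp}_4$, and $\mathsf N$ is a regular nilpotent element \cite{BH}. So $(\operatorname{ad}\mathsf N)^6\ne0$, a contradiction.

For general $l$, let the last $l$ points coalesce. By the factorisation theorem \cite[Theorem 6.1]{BFM}, the nearby cycles have a subquotient given by the KZ system with weights $(\rho,\varpi_3,l\varpi_1)$. Since $l$ is odd, this is the previous system up to a twist of finite order. The relation $(\operatorname{ad}\mathsf N)^3=0$ would pass to this subquotient, so we reach the same contradiction.
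\end{example}

\begin{example}
Let $N$ be prime and let $(U,f)$ be a non-resonant chain. Let $\widehat X$ be the normalisation of $X$ in the cover $u^N=f$. The cover is totally ramified along the boundary, so
\[
h(\widehat X,\one)=h(X,\one)\oplus\bigoplus_{a=1}^{N-1}h_c(U,f^a).
\]
The first summand is a sum of Tate motives, and each $(U,f^a)$ is non-resonant. So the whole motive of the projective variety $\widehat X$ is a finite-dimensional Chow motive.
\end{example}

\begin{example}
Let $\kk=\mathbb F_q$, and let $M$ be the motive of a non-resonant chain of length $m$. By finite-dimensionality, the Frobenius endomorphism of $M$ is killed by its characteristic polynomial on cohomology \cite{Kimura,Andre}. The roots of this polynomial have absolute value $q^{m/2}$. On the other hand, Frobenius acts on $\Hom(\one,M(j)[i])$ by $q^j$. Hence these motivic cohomology groups vanish for all $i$ unless $2j=m$. For odd $m$ they all vanish, as the conjectures of Beilinson and Parshin predict.
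\end{example}

\subsection{Problems}

\begin{problem}
Prove that $M(U,f)$ is finite-dimensional for every resonant chain.
\end{problem}

For a chain of Katz type, Theorem \ref{t:main} controls the mixed motive $h_c(U,f)$. We do not know how to pass from it to the individual terms of its weight complex.

\begin{problem}
Prove that every KZ motive is a subquotient of the cohomology of a Schur-finite motive.
\end{problem}

Proposition \ref{p:summand} applies to all Schechtman--Varchenko arrangements. The chain condition is used only in Section \ref{s:van}, where it ensures that $W$ maps onto $I_m$. At a branch vertex, the translations allowed by the different branches must agree. This replaces the sum in \eqref{e:rec} by an intersection, and the proof of Lemma \ref{l:P}(3) no longer applies.

\end{document}
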